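# The critical exponent of the contact process on a tree at its second phase transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Between its two critical values, the contact process on a regular tree survives but leaves every finite set. It accumulates on a random subset of the boundary, whose Hausdorff dimension reaches half that of the boundary at the second critical value. We prove that it does so with a square-root singularity, on every regular tree of degree at least 3, as conjectured by analogy with branching random walks. The proof views the infected region as a tree with infinitely many types and cuts it at the vertices of one chosen type. We deduce that, at the second critical value, the root is infected after time $T$ with probability of order $T^{-1/2}$.

**MSC2020 subject classification:** 60K35, 60J80, 82C27

**Key words:** contact process, weak survival, critical exponent, infinitely many types, renewal

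## 1 Introduction

R. Pemantle [17] discovered that the contact process on a regular tree has two phase transitions. The case of degree 3 was completed by T. Liggett [14] and A. Stacey [20]. Above a first infection rate $\lambda_1$ the process may survive, and above a second rate $\lambda_2>\lambda_1$ it may return to the root forever. The first transition has mean-field exponents, by work of C. C. Wu [23], D. Barsky and C. C. Wu [4], and R. Schonmann [18].

The second transition is less well understood. Proving a conjecture of Liggett [15], S. Lalley and T. Sellke [13] showed that for $\lambda\le\lambda_2$ the infection reaches a set of ends whose dimension is at most half that of the boundary. Lalley [11] showed that the inequality is strict below $\lambda_2$. For branching random walks, the dimension approaches one half with critical exponent $1/2$. This is explicit in the isotropic case [15]. It was proved for anisotropic walks by I. Hueter and Lalley [9], and on hyperbolic groups by V. Sidoravicius, L. Wang and K. Xiang [19].

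The conjecture that the contact process has the same exponent comes from this work of Lalley and his coauthors; see the survey [12]. To our knowledge it has remained open in every degree. The proofs for branching random walks use linear equations for the mean number of particles, which the contact process does not satisfy. Our aim is to prove the conjecture, in the form of an asymptotic equivalence.

To this end we use the reduction introduced by L. de Raphélis [7] for Galton–Watson trees with infinitely many types. One keeps a single type, turns the other vertices into sterile leaves, and records the skipped generations as edge lengths. These lengths are then controlled by a drift condition along a size-biased spine. E. Aïdékon and de Raphélis [1] applied this idea to the range of a random walk, keeping the edges of local time one. We will keep the edges across which the infection is sent exactly once and is never sent back.

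### 1.1 The Green function up to the second critical value

Let $\mathbb T$ be the tree in which every vertex has $d+1\ge3$ neighbours. We fix a root $o$ and a geodesic line $(x_k)_{k\in\mathbb Z}$ with $x_0=o$. We write $|x-y|$ for the distance, $|y|=|y-o|$, and $B_R(y)$ for the closed ball of radius $R$.

We use the graphical representation on $\mathbb T\times\mathbb R$ (see [16]). Each vertex carries recovery *marks* at rate 1, and each oriented edge carries *arrows* at rate $\lambda$. A *path* moves forward in time, may follow arrows, and meets no mark. We write $(x,s)\to(y,t)$ if a path joins these points. Under $\mathbf P_x$, the infected set at time $t$ is $\xi_t=\{y:(x,0)\to(y,t)\}$. We omit the subscript when $x=o$. The value $\lambda_2$ is the infimum of the rates for which, with positive probability, $o$ is infected at arbitrarily large times.

We let

- $p_t(x,y)=\mathbf P_x(y\in\xi_t)$;
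- $L_y$ be the total time during which $y$ is infected;
- $G(x,y)=\mathbf E_x[L_y]$ and $G_n=G(o,x_n)$;
- $u_n$ be the probability that $x_n$ is ever infected;
- $\Gamma_x=\int_0^\infty\mathbf P_x(\xi_t\in\cdot)\,dt$, a measure on finite sets $A\subset\mathbb T$.

The strong Markov property gives $u_{n+m}\ge u_nu_m$. Hence
$$\beta=\beta(\lambda):=\lim_n u_n^{1/n}=\sup_n u_n^{1/n},\qquad u_n\le\beta^n,\qquad \beta\ge\frac{\lambda}{1+\lambda}.\tag{1.1}$$
Truncating time shows that $\beta$ is a supremum of continuous non-decreasing functions of $\lambda$. It is therefore non-decreasing and left-continuous.

We use two results of [13]. The first is that
$$\beta(\lambda)\le d^{-1/2}\qquad\text{for }\lambda\le\lambda_2.\tag{1.2}$$
For the second, put two ends at distance $d^{-k}$ when their rays from $o$ share $k$ edges, so that the boundary has dimension 1. For $\lambda_1<\lambda\le\lambda_2$, almost surely on survival, the set of ends at which the infection accumulates has Hausdorff dimension
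$$\delta(\lambda)=\frac{\log(d\beta(\lambda))}{\log d}.\tag{1.3}$$

Let $\varphi$ be an automorphism of $\mathbb T$ such that $\varphi(x_k)=x_{k+1}$ for all $k$.

**Theorem 1.** *Let $\lambda_*\in(0,\lambda_2]$. There is an interval $I=[\lambda_0,\lambda_*]$, with $\lambda_0<\lambda_*$, on which the following convergences hold uniformly as $n\to\infty$.*

*(i) The sequences $\beta^{-n}G_n$ and $\beta^{-n}u_n$ converge to positive and finite limits. We denote the first limit by $g(\lambda)$.*

*(ii) For every $R\ge0$ and every $F\subset B_R(o)$ containing $o$, the sequence $\beta^{-n}\,\Gamma_o\big(A\cap B_R(x_n)=\varphi^nF\big)$ converges to a finite limit $g_{R,F}(\lambda)$.*

*The functions $g$ and $g_{R,F}$ are left-continuous at $\lambda_*$.*

For fixed $\lambda<\lambda_2$, estimates on these quantities go back to [11, 18]. They rely on the exponential decay of $p_t(o,o)$, which is lost at $\lambda_2$. What matters here is that Theorem 1 includes $\lambda_*=\lambda_2$.

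### 1.2 The critical exponent

**Theorem 2.** *For every $d\ge2$ there are constants $C_d,C_d'\in(0,\infty)$ such that, as $\lambda\uparrow\lambda_2$:*

*(i)* $\quad d^{-1/2}-\beta(\lambda)\sim C_d\sqrt{\lambda_2-\lambda}$;

*(ii)* $\quad\dfrac12-\delta(\lambda)\sim\dfrac{C_d\sqrt d}{\log d}\,\sqrt{\lambda_2-\lambda}$;

*(iii)* $\quad G_0(\lambda_2)<\infty$ *and* $G_0(\lambda_2)-G_0(\lambda)\sim C_d'\sqrt{\lambda_2-\lambda}$.

We will show that the derivative of $\log\beta$ is asymptotic to a constant multiple of $1/(1-d\beta^2)$. This term counts the places, far from the line $(x_k)$, where an infection travelling along that line can have a pivotal point.

Obtaining a square root from such a differential relation follows S. Gouëzel and Lalley [8], and [19]. We also borrow tree and triangle diagrams from [3], ghost points from [2], and a form of Russo's formula used by A. Sturm and J. Swart [21]. A related jump of dimension, for percolation on the product of a tree and a lattice, was established by T. Hutchcroft and M. Pan [10].

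### 1.3 Reduction of the infected tree to one type

An arrow is *sent* if it starts from an infected point. The vertices that are ever infected form a subtree of $\mathbb T$. Give each non-root vertex of this subtree, as its type, the list of arrows sent in either direction along the edge to its parent. There are infinitely many types, and the two sides of an edge interact only through this list.

**Definition 1.** A vertex is a *renewal vertex* if its parent sends it exactly one arrow and it sends no arrow to its parent.

Following [7], attach each infected vertex to its last strict ancestor that is a renewal vertex, or to $o$ if there is none. The length of the new edge is the distance between the two. Renewal vertices are the vertices of type 1 in [7], and the others become leaves. We only need to follow this reduction along the line $(x_k)$.

Let $\mathbb T_k$ be the component of $x_k$ after the edge $x_{k-1}x_k$ is removed. The *process in* $H\subset\mathbb T$ uses only paths that stay in $H$. It may send arrows out of $H$, and these have no effect. Starting all processes from $(o,0)$, we define five measures on $[0,\infty)$.

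- $\mathbf b_n(dt)$ is the probability that the process in $\mathbb T_0\setminus\mathbb T_n$ sends no arrow to $x_{-1}$ and exactly one to $x_n$, at a time in $dt$. We set $\mathbf b_0=\delta_0$.
- $\mathbf f_n(dt)$ is the same, with the further condition that none of $x_1,\dots,x_{n-1}$ is a renewal vertex.
- $\mathbf a_n(dt)$ is the probability that the process in $\mathbb T\setminus\mathbb T_n$ sends exactly one arrow to $x_n$, at a time in $dt$, and has no renewal vertex among $x_1,\dots,x_{n-1}$.
- $\mathbf e_n(dt)/dt$ is the probability that the process in $\mathbb T_0$ never sends an arrow to $x_{-1}$, has no renewal vertex among $x_1,\dots,x_n$, and contains $x_n$ at time $t$.
- $\mathbf h_n(dt)/dt$ is the probability that the whole process has no renewal vertex among $x_1,\dots,x_n$ and contains $x_n$ at time $t$.

Their total masses are denoted by $b_n,f_n,a_n,e_n,h_n$. In the reduced tree, a renewal vertex has on average $d^nf_n$ children of type 1 with edge length $n$.

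**Proposition 1.** *We have $\mathbf b_i*\mathbf b_j\le\mathbf b_{i+j}$ and, for $n\ge1$,*
$$\mathbf b_n=\sum_{k=1}^n\mathbf f_k*\mathbf b_{n-k},\qquad p_t(o,x_n)\,dt=\mathbf h_n+\sum_{\substack{i\ge1,\ j\ge0\\ i+j\le n}}\mathbf a_i*\mathbf b_{n-i-j}*\mathbf e_j.\tag{1.4}$$

*Proof.* If $x_k$ is a renewal vertex, no path from $(o,0)$ leaves $\mathbb T_k$ after entering it. Therefore:

(a) the process in $\mathbb T\setminus\mathbb T_k$ sends exactly one arrow to $x_k$, say at time $\sigma$;

(b) the process in $\mathbb T_k$ started from $(x_k,\sigma)$ sends no arrow to $x_{k-1}$.

Conversely, under (a) and (b), the whole process is the union of these two processes and $x_k$ is a renewal vertex. The two processes use marks and arrows issued from disjoint sets of vertices. Thus probabilities multiply and times add at a renewal vertex. The same holds for the restricted processes. Cutting at $x_i$, at the first renewal vertex, or at the first and last ones gives the three claims. ∎

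The next proposition plays the role of the tail hypothesis on edge lengths in [7].

**Proposition 2.** *Let $\lambda_*\in(0,\lambda_2]$. There are $\lambda_0<\lambda_*$, $C<\infty$ and $\theta<1$ such that, for $\lambda\in[\lambda_0,\lambda_*]$ and $0\le k\le n'\le n$,*
$$\mathbf E\big[L_{x_n};\ \text{none of }x_{k+1},\dots,x_{n'}\text{ is a renewal vertex}\big]\le C\beta^n\theta^{\,n'-k}.$$

Section 2 proves Proposition 2 and Theorem 1. Section 3 proves Theorem 2, and Section 4 applies it to the last infection of the root. The appendix proves the equality $\beta(\lambda_2)=d^{-1/2}$.

## 2 Proof of Theorem 1

### 2.1 Preliminaries

Constants $c,C\in(0,\infty)$ depend only on $d$ and $\lambda_*$ unless stated otherwise. We use the following standard properties of the graphical representation [5, 16].

- **Duality.** Its law is invariant under reversing time and the direction of all arrows.
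- **Harris inequality.** Functions that increase with the arrows and decrease with the marks are positively correlated.
- **BK inequality.** The probability that several connections are realised by disjoint paths is at most the product of their probabilities.
- **Mecke formula.** An expected sum over Poisson points equals the integral, against their intensity, of the expectation with one point added.

Counting paths by their number of jumps gives
$$\sum_{y:\,|y-x|\ge k}p_t(x,y)\le\sum_{j\ge k}\frac{((d+1)\lambda t)^j}{j!}.\tag{2.1}$$

Let $\langle x,y,z\rangle$ be the number of edges of the subtree spanned by $x,y,z$, and let $v_0$ be their median. For fixed $1\le\tau<\sqrt d$ and $\lambda\le\lambda_2$,
$$\sum_v\beta^{|x-v|+|v-y|+|v-z|}\,\tau^{|v-v_0|}\le C_\tau\,\beta^{\langle x,y,z\rangle}.\tag{2.2}$$
Indeed, suppose that $v$ is at distance $k$ from this subtree and projects to a point at distance $j$ from $v_0$. There are at most $6d^k$ such vertices. Each contributes $\beta^{\langle x,y,z\rangle+j+3k}\tau^{j+k}$. By (1.2), both $\beta\tau$ and $d\beta^3\tau$ are at most $\tau/\sqrt d<1$.

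### 2.2 Estimates on occupation times

**Proposition 3.** *There is $\lambda_0<\lambda_*$ such that, for $\lambda\in I=[\lambda_0,\lambda_*]$ and all $x,y,z$,*
$$c\beta^{|x-y|}\le G(x,y)\le C\beta^{|x-y|},\qquad \mathbf E_x[L_yL_z]\le C\beta^{\langle x,y,z\rangle}.$$

*Proof.* We take $\lambda_0\ge\lambda_*/2$, so that $\beta\ge\underline\beta:=\lambda_*/(2+\lambda_*)$. Set $J=(2d/\underline\beta)^2$, and fix $\varepsilon\in(0,1/8]$ such that $J^\varepsilon<\sqrt d$.

*First step.* We show that
$$\mathbf P_x(L_y\ge\ell)\le C\beta^{|x-y|}\ell^{-1+\varepsilon}\qquad(\ell>0).\tag{2.3}$$
The idea is that a long infection of $y$ gives many chances to reach a more distant vertex, and (1.1) bounds the probability of doing so.

Let $\gamma=\beta(\lambda_*)^{1+\varepsilon}$. Choose $m$ and $T$ such that, at $\lambda_*$, the probability of infecting $x_m$ before time $T$ exceeds $\gamma^m$. By continuity this holds on some interval $I=[\lambda_0,\lambda_*]$, which we now fix. For $j\ge1$, the probability $\pi$ of infecting $x_{jm}$ before time $jT$ is then at least $\gamma^{jm}$.

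Choose $z$ with $|y-z|=jm$ and $|x-z|=|x-y|+jm$. Let $\sigma_1$ be the first infection time of $y$, and let $\sigma_{i+1}=\inf\{t\ge\sigma_i+jT:y\in\xi_t\}$. Trial $i$ succeeds if $\sigma_i<\infty$ and a path from $(y,\sigma_i)$ reaches $z$ within time $jT$. Decomposing according to the first success gives, for every $N\ge1$,
$$\mathbf P_x(\text{some success})\ge N\pi\,\mathbf P_x(\sigma_N<\infty,\ \text{no success}).$$
The left side is at most $\beta^{|x-z|}$. If $\sigma_N=\infty$, then $L_y\le(N-1)jT$. Taking $N=\lceil\gamma^{-jm}\rceil$, we obtain
$$\mathbf P_x(L_y>jT\gamma^{-jm})\le2\beta^{|x-y|+jm}\le2\beta^{|x-y|}\gamma^{jm/(1+\varepsilon)}.$$
Since $1/(1+\varepsilon)>1-\varepsilon$, this proves (2.3) for large $\ell$. For bounded $\ell$, it follows from (1.1).

*Second step.* We improve the exponent in (2.3). Fix $\ell\ge1$ and place independent Poisson *ghosts* on $\{y\}\times\mathbb R$ at rate $1/\ell$. They may be regarded as arrows leading out of the tree. By (2.3), the probability that the process from $v$ reaches a ghost is at most
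$$\mathbf E_v[1\wedge(L_y/\ell)]\le C\beta^{|v-y|}\ell^{-1+\varepsilon}.\tag{2.4}$$
Let $\mathcal G$ be the event that two ghosts are reached. Then $\mathbf P_x(\mathcal G)\ge c\,\mathbf P_x(L_y\ge\ell)$.

Put $J_v=\ell^2J^{|v-y|}$. By (2.3) and the choice of $J$,
$$\mathbf P_x(\exists v:L_v>J_v)\le C\beta^{|x-y|}\ell^{-2+2\varepsilon}\sum_v(2d)^{-|v-y|}\le C\beta^{|x-y|}\ell^{-2+2\varepsilon}.$$

Suppose that $\mathcal G$ holds and that $L_v\le J_v$ for all $v$. Take paths to two ghosts, and let $(v,r)$ be their last common point. The vertex $v$ has been infected for a total time at most $J_v$ before $r$. There are two cases:

- an arrow goes from $v$ to a neighbour $v'$ at time $r$, and disjoint paths lead from $(v,r)$ and $(v',r)$ to ghosts;
- $(v,r)$ is a ghost, and a path leads from it to a later ghost.

The Mecke formula, independence of past and future, the BK inequality and (2.4) bound the probability of these cases by
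$$C\sum_v\mathbf E_x[L_v\wedge J_v]\,\beta^{2|v-y|}\ell^{-2+2\varepsilon}.$$
By (2.3), $\mathbf E_x[L_v\wedge J_v]\le C\beta^{|x-v|}J_v^\varepsilon$. Applying (2.2) with $z=y$ and $\tau=J^\varepsilon$, we conclude that
$$\mathbf P_x(L_y\ge\ell)\le C\beta^{|x-y|}\ell^{-2+4\varepsilon}\le C\beta^{|x-y|}\ell^{-3/2}.$$
Integration gives the upper bound on $G$.

*Third step.* Consider paths to two infected points $(y,s)$ and $(z,t)$. Either one path passes through the endpoint of the other, or they separate for the last time at an arrow. The same inequalities, integrated over $s$ and $t$, give
$$\mathbf E_x[L_yL_z]\le C\sum_v\beta^{|x-v|+|v-y|+|v-z|},\tag{2.5}$$
and (2.2) applies.

Finally, a path from $o$ to $x_{n+m-1}$ must use an arrow from $x_{n-1}$ to $x_n$. Hence the sequence $(\lambda G_{n-1})_{n\ge1}$ is submultiplicative. Its exponential rate is $\beta$, because $u_n\le G_n\le C\beta^n$. Fekete's lemma gives $\lambda G_{n-1}\ge\beta^n$. ∎

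From now on, $\lambda\in I$.

**Lemma 1.** *We have $c\beta^n\le b_n\le u_n\le\beta^n$ and $\sum_{n\ge1}f_n\beta^{-n}=1$. Moreover, $a_1$, $e_0$ and $\mathbf f_1((1,\infty))$ are at least $c$.*

*Proof.* For $n\ge1$, let $X$ and $Y$ be the occupation times of $x_0$ and $x_{n-1}$ by the process in $\mathbb T_0\setminus\mathbb T_n$. The arrows leaving this set are independent of that process, so
$$b_n=\mathbf E\big[\lambda Y\exp(-\lambda(X+Y))\big].$$
Cut a path from $x_{-1}$ to $x_n$ at its first arrow into $x_n$, and at its last earlier arrow from $x_{-1}$ to $x_0$. This gives $G_{n+1}\le\lambda^2G_0^2\,\mathbf E[Y]$, so $\mathbf E[Y]\ge c\beta^n$. Proposition 3 also gives $\mathbf E[Y(X+Y)]\le C\beta^n$. By Jensen's inequality under the law biased by $Y$,
$$b_n\ge\lambda\mathbf E[Y]\exp\Big(-\lambda\frac{\mathbf E[Y(X+Y)]}{\mathbf E[Y]}\Big)\ge c\beta^n.$$
The inequality $b_n\le u_n$ is immediate. By (1.4), for $0\le z<1$,
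$$\sum_n b_n\beta^{-n}z^n=\Big(1-\sum_n f_n\beta^{-n}z^n\Big)^{-1}.$$
The left side is finite and diverges as $z\uparrow1$, which proves the second claim. For the last claim, require that $o$ recover after sending either no arrow, or a single arrow to $x_1$ at a time larger than 1. ∎

Thus $(f_n\beta^{-n})$ is a probability law. It is the law of the edge lengths along the spine of the reduced tree, after an exponential tilt.

### 2.3 Proof of Proposition 2

#### 2.3.1 Exploration along the line

For $k\ge1$, let $\mathcal C_k$ be the set of space-time points infected by the process in $\mathbb T\setminus\mathbb T_k$. Let $\mathcal F_k$ be generated by $\mathcal C_k$ and the marks and arrows issued from it. Let $S_k$ be the set of times at which $\mathcal C_k$ sends an arrow to $x_k$; it is finite by Proposition 3. We set $\mathcal C_0=\emptyset$ and $S_0=\{0\}$, and take $\mathcal F_0$ trivial. Our Lyapunov function will be built from
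$$N_k=\#\{i\in\mathbb Z:S_k\cap[i,i+1)\ne\emptyset\}.$$

Replace the marks and arrows issued from $\mathcal C_k$ by independent copies. Since $\mathcal C_k$ is discovered forward in time, the result is a graphical representation independent of $\mathcal F_k$. In this new representation, let $L^k_y$ be the occupation time of $y$ by the infection started from $\{x_k\}\times S_k$.

Every infected point outside $\mathcal C_k$ belongs to this new infection. Indeed, a path to such a point leaves $\mathcal C_k$ for the last time through an arrow to $x_k$. In particular, $L_{x_n}\le L^k_{x_n}$ for $n\ge k$.

**Lemma 2.** *For $0\le k\le n$ and all $y,z$,*
$$cN_k\beta^{n-k}\le\mathbf E[L_{x_n}\mid\mathcal F_k]\le CN_k\beta^{n-k},\tag{2.6}$$
$$\mathbf E[L^k_yL^k_z\mid\mathcal F_k]\le CN_k\beta^{\langle x_k,y,z\rangle}+CN_k^2\beta^{|x_k-y|+|x_k-z|}.\tag{2.7}$$
*The bound (2.7) also holds with $L^k_z$ replaced by $\mathbf 1_{\{L_z^k>0\}}$.*

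*Proof.* Cover $\{x_k\}\times S_k$ by $N_k$ unit time segments. The infection started from a whole segment does not depend on the marks on that segment. When there are no such marks, it equals the infection started from the bottom of the segment. Its law is therefore at most $\exp(1)$ times the law of the latter. Proposition 3 now gives the upper bound in (2.6).

Two infected points are either reached from the same segment, or reached by disjoint paths from two segments. Proposition 3 and the BK inequality give (2.7). After its first infection, $z$ has no mark for one unit of time with probability $\exp(-1)$. The Harris inequality, applied after that time, gives the version with the indicator.

For the lower bound, use only paths in $\mathbb T_k$. Let $O$ be the set of times at which $x_k$ is infected by an independent process in $\mathbb T_k$ started from $x_n$. With probability at least $\exp(-1)u_{n-k}$, the set $O$ contains a unit interval. By duality,
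$$\mathbf E[L_{x_n}\mid\mathcal F_k]\ge\int\mathbf P(t\in S_k+O\mid\mathcal F_k)\,dt\ge\exp(-1)\,u_{n-k}\,\mathrm{Leb}(S_k+[0,1]).$$
The last factor is at least $N_k/2$, and Lemma 1 concludes the proof. ∎

#### 2.3.2 Change of measure

Fix $n$ and define $d\widehat{\mathbf P}=G_n^{-1}L_{x_n}\,d\mathbf P$. Under $\widehat{\mathbf P}$ we have $N_k\ge1$ for $k\le n$. We establish three estimates.

*A drift condition.* By (2.6), $N_j\le C\,\mathbf E[L_{x_j}\mid\mathcal F_j]$. Jensen's inequality, (2.6) and (2.7) then give, for $k\le j\le n$,
$$\widehat{\mathbf E}[N_j\mid\mathcal F_k]\le\frac{C\,\mathbf E[N_j^2\mid\mathcal F_k]}{\beta^{j-k}N_k}\le\frac{C\,\mathbf E[L_{x_j}^2\mid\mathcal F_k]}{\beta^{j-k}N_k}\le C(1+\beta^{j-k}N_k).\tag{2.8}$$
We can therefore fix integers $m,K\ge1$ such that, whenever $k+m\le n$,
$$\widehat{\mathbf E}\big[\sqrt{N_{k+m}}\mid\mathcal F_k\big]\le\tfrac12\sqrt{N_k}\qquad\text{on }\{N_k>K\}.\tag{2.9}$$

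*Creating a renewal vertex.* Suppose that $k<n$ and $1\le N_k\le K$. Let $X$ be the total time during which $x_k$ would be infected if it received only the infections at the times in $S_k$. Given $\mathcal F_k$, the variable $X$ dominates a standard exponential variable and has mean at most $2K$. Hence $X\in[1/2,8K]$ with probability at least $\exp(-1/2)-1/4$.

Consequently, with $\mathbf P$-probability at least $c$, the vertex $x_k$ sends exactly one arrow during this time, and this arrow goes to $x_{k+1}$. Condition (a) in the proof of Proposition 1 then holds at $x_{k+1}$. The expectation of $L_{x_n}$ on condition (b) is at least $b_{n-k-1}e_0\ge c\beta^{n-k}$. By (2.6), there is $c_0>0$ such that
$$\widehat{\mathbf P}(x_{k+1}\text{ is a renewal vertex}\mid\mathcal F_k)\ge c_0\qquad\text{on }\{N_k\le K\}.\tag{2.10}$$

*Detecting a failure.* Set $\rho=k+1$ if $\#S_{k+1}\ne1$. Otherwise, let $\rho$ be the first $j$ for which $\mathcal C_j$ sends an arrow from $x_{k+1}$ to $x_k$. This is a stopping time. Every infected point belongs to some $\mathcal C_j$, so $\rho=\infty$ exactly when $x_{k+1}$ is a renewal vertex.

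Let $k<j\le n$. If $j<\rho<\infty$, then $L^j_{x_k}>0$. By Lemma 2,
$$\widehat{\mathbf P}(j<\rho<\infty\mid\mathcal F_j)\le\frac{CN_j^2\beta^{n-k}}{N_j\beta^{n-j}}=CN_j\beta^{j-k}.$$
Using (2.8), we get
$$\widehat{\mathbf P}(j<\rho<\infty\mid\mathcal F_k)\le C\beta^{j-k}\qquad\text{on }\{N_k\le K\}.\tag{2.11}$$

#### 2.3.3 Iteration

We now make successive attempts, as in the construction of regeneration times in [22]. The conclusion is an analogue of the separation of masses in [6].

Fix $n'\le n$, and let $E_k$ be the event that none of $x_{k+1},\dots,x_{n'}$ is a renewal vertex. We show by backward induction on $k\le n'$ that
$$\widehat{\mathbf P}(E_k\mid\mathcal F_k)\le M\theta^{\,n'-k}\big(1+\eta\sqrt{N_k}\big).\tag{2.12}$$
The constants are chosen in the following order: $\eta>0$ small, $\theta\in[d^{-1/8},1)$ close to 1, and $M\ge\theta^{-m}$ large.

The claim is trivial if $n'-k<m$, so assume that $n'-k\ge m$. On $\{N_k>K\}$, it follows from (2.9) and the claim at $k+m$, provided that $\theta^{-m}(1+\eta/2)\le1+\eta$.

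On $\{N_k\le K\}$, the event $E_k$ implies $\rho<\infty$. Apply the induction hypothesis at $j$ on each event $\{\rho=j\}$ with $j\le n'$, and use (2.11) for the remainder. This gives
$$\frac{\widehat{\mathbf P}(E_k\mid\mathcal F_k)}{M\theta^{\,n'-k}}\le\sum_{j=k+1}^{n'}\theta^{k-j}\,\widehat{\mathbf P}(\rho=j\mid\mathcal F_k)+\eta\sum_{j=k+1}^{n'}\theta^{k-j}\,\widehat{\mathbf E}\big[\sqrt{N_j};\rho=j\mid\mathcal F_k\big]+\frac CM.$$
By the Cauchy–Schwarz inequality, (2.8) and (2.11), the expectation in the second sum is at most $Cd^{-(j-k)/4}$. The second term is thus at most $c_0/4$ for small $\eta$, uniformly in $\theta\ge d^{-1/8}$.

By (2.10) and (2.11), the first term is at most
$$1-c_0+C\sum_{i\ge1}(\theta^{-i}-1)d^{-i/2},$$
which is at most $1-c_0/2$ for $\theta$ close to 1. The third term is at most $c_0/4$ for large $M$. The total is at most 1, which proves (2.12).

Finally, (2.8) and $N_0=1$ give $\widehat{\mathbf E}[\sqrt{N_k}]\le C$. Taking expectations in (2.12) and multiplying by $G_n\le C\beta^n$ proves Proposition 2. ∎

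### 2.4 Conclusion of the proof of Theorem 1

By the factorisation in Proposition 1, each of $h_n$, $a_ne_0$, $a_1e_n$ and $a_1f_ne_0$ is the expectation of $L_{x_n}$ or $L_{x_{n+1}}$ on an event where $n-1$ consecutive vertices before the target are not renewal vertices. Proposition 2 and Lemma 1 yield
$$a_n+e_n+f_n+h_n\le C\theta^n\beta^n.\tag{2.13}$$

The probability laws $(q_n)_{n\ge1}$ with $q_1\ge c$ and $q_n\le C\theta^n$ form a compact family. For each of them, $(1-\sum q_nz^n)/(1-z)$ is analytic for $|z|<1/\theta$ and has no zero in the closed unit disc. By compactness, its reciprocal is uniformly bounded on some disc of radius larger than 1. When $q_n=f_n\beta^{-n}$, the partial sums of the Taylor coefficients of this reciprocal are the numbers $b_n\beta^{-n}$. These therefore converge uniformly on $I$.

Equations (1.4) and (2.13) now give the uniform convergence of $\beta^{-n}G_n$.

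For (ii), cut at the first and last renewal vertices among $x_1,\dots,x_{n-R}$. If the last one is $x_{n-j}$, then $B_R(x_n)\subset\mathbb T_{n-j}$, so the condition on this ball concerns only the final piece. We obtain the second identity of (1.4), for total masses, with new weights in place of $h_n$ and $e_j$. By translation invariance, the new $e_j$ does not depend on $n$. Proposition 2 gives (2.13) for these weights, with a constant depending on $R$. Uniform convergence follows.

For $u_n$, note that $\mathbf P(0<L_{x_n}\le t)\le tu_n$. Taking $t=\theta^{(n'-k)/2}$ shows that Proposition 2 holds with $\mathbf 1_{\{L_{x_n}>0\}}$ in place of $L_{x_n}$ and $\sqrt\theta$ in place of $\theta$. The same decomposition then applies. The limits in (i) are positive by Lemma 1.

For a finite non-empty set $F'$, the quantity $\Gamma_o(F'\subset A)$ is finite, and it is left-continuous in $\lambda$ by monotone convergence. By inclusion–exclusion and the left-continuity of $\beta$, each term of the sequence in (ii) is left-continuous. So is its uniform limit. The function $g$ is the case $R=0$. ∎

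## 3 Proof of Theorem 2

We now take $\lambda_*=\lambda_2$. We fix a target $x=x_n$ and write
$$W(y)=\beta^{|y|+|y-x|}.$$
All estimates are uniform in $n\ge0$ and $\lambda\in I$.

### 3.1 Pivotal points

Let
$$\Pi(y)=(\Gamma_o\otimes\Gamma_x)\big(\{(A,B):A\cap B=\{y\}\}\big).$$
We claim that, in integrated form,
$$\frac{d}{d\lambda}(\lambda G_n)=\sum_y\Pi(y).\tag{3.1}$$

Call $(y,r)$ *pivotal* for a connection if the connection holds and all its paths pass through $(y,r)$. By Russo's formula [5, 21], minus the derivative of $p_t(o,x)$ with respect to the recovery rate is the expected Lebesgue measure of the set of pivotal points.

Let $A$ be the set infected at time $r$, and let $B=\{z:(z,r)\to(x,t)\}$. The point $(y,r)$ is pivotal exactly when $A\cap B=\{y\}$. These two sets are independent. By duality, $B$ has the law of $\xi_{t-r}$ under $\mathbf P_x$.

With recovery rate $\nu$, the Green function is $\nu^{-1}G_n(\lambda/\nu)$. Integrating Russo's formula over $t$ and over the recovery rate, and using Tonelli's theorem, gives (3.1).

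### 3.2 Estimates on bypasses

We must show that an infection which goes to $y$ and then to $x$ is unlikely to have a long bypass. The reduction gives the following estimate in time. Set
$$\mathbf m_i(dt)=\beta^{-i}p_t(o,x_i)\,dt+\mathbf 1_{\{i=0\}}\delta_0(dt).$$

**Lemma 3.** *For all $k\in\mathbb Z$ and $t\in\mathbb R$,*
$$\sum_{i,j\ge0:\ j-i=k}(\mathbf m_i*\mathbf m_j)([t,t+1])\le C.$$

*Proof.* By (1.4) and Lemma 1, $\mathbf U=\sum_i\beta^{-i}\mathbf b_i$ is the renewal measure of the probability law $\sum_i\beta^{-i}\mathbf f_i$. This law gives mass at least $c$ to $(1,\infty)$. Hence $\mathbf U([t,t+1])\le C$ for all $t$.

Expand $\mathbf m_i$ and $\mathbf m_j$ using (1.4), noting that $\mathbf m_0=\mathbf h_0+\delta_0$. By (2.13) and Proposition 3, the terms that contain a factor $\mathbf h$ or the added Dirac mass have bounded total mass.

In the remaining terms, fix the lengths of the four pieces $\mathbf a$ and $\mathbf e$. The convolution of the two middle pieces is at most $\beta^{-l}\mathbf b_l$, where $l$ is the sum of their lengths. Distinct values of $i$ give distinct values of $l$, so the sum over $i$ is at most $\mathbf U$. Convolving with the four end pieces and summing over their lengths costs a bounded factor, by (2.13). ∎

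Let $\mathbf M$ be the product of Lebesgue measure on $\{(s,t):s,t>0\}$ with the law of the graphical representation. For $D\ge0$, consider three paths
$$\gamma_1:(o,-s)\to(y,0),\qquad\gamma_2:(y,D)\to(x,D+t),\qquad\gamma_3:(o,-s)\to(x,D+t).$$
Let $-r$ be the supremum of the times at which $\gamma_3$ and $\gamma_1$ coincide. Let $D+r'$ be the first time at which $\gamma_3$ and $\gamma_2$ coincide. We call $r+D+r'$ the *duration of the bypass*.

**Lemma 4.** *There is a function $\chi(T)$, tending to 0 as $T\to\infty$, such that for all $y$, $D\ge0$ and $T\ge1$,*
$$\mathbf M(\text{three such paths exist, with a bypass of duration at least }T)\le\chi(T)\,W(y).$$

*Proof.* Let $v$ be the position of $\gamma_1$ just after time $-r$, with $v=y$ if $r=0$. Let $w$ be the position of $\gamma_2$ just before time $D+r'$, with $w=y$ if $r'=0$. When $r>0$ the separation occurs at an arrow incident to $v$. When $r'>0$ the junction occurs at an arrow incident to $w$.

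Between these times there are three disjoint paths. One goes from $(v,-r)$ to $(y,0)$, and one from $(y,D)$ to $(w,D+r')$. The third is the bypass, which starts within distance 1 of $v$ and ends within distance 1 of $w$.

Put $q_l(t)=\max_{|l'-l|\le2}p_t(o,x_{l'})$. Apply the Mecke formula and the BK inequality, and use Proposition 3 to integrate the connections before $-r$ and after $D+r'$. The measure to be estimated is at most
$$C\sum_{v,w}\beta^{|v|+|v-y|+|y-w|+|w-x|}\int\mathbf 1_{\{\sigma+D\ge T\}}\,q_{|v-w|}(\sigma+D)\,(\mathbf m_{|v-y|}*\mathbf m_{|w-y|})(d\sigma).\tag{3.2}$$
The Dirac mass in $\mathbf m_0$ accounts for the cases $r=0$ and $r'=0$.

Let $\alpha$ and $\alpha'$ denote the distances to the segments $[o,y]$ and $[y,x]$. By (1.2), the power of $\beta$ in (3.2) is at most $W(y)\,d^{-\alpha(v)-\alpha'(w)}$. We claim that, for all $i,j,l$,
$$\sum_{\substack{|v-y|=i,\ |w-y|=j\\|v-w|=l}}d^{-\alpha(v)-\alpha'(w)}\le16(l+1)^2\,\mathbf 1_{\{|i-j|\le l\}}.\tag{3.3}$$

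To see this, root the tree at $y$. The last common ancestor $z$ of $v$ and $w$ lies in generation $(i+j-l)/2$, and both are at most $l$ generations below it. In any generation, at most $2d^k$ vertices satisfy $\alpha=k$.

The sum of $d^{-\alpha}$ over the descendants of $z$ in generation $i$ equals $d^{-\alpha(z)}$ if $z\notin[o,y]$, and is at most $2(l+1)$ otherwise. The same holds for $\alpha'$. Finally, summing over the generation of $z$,
$$\sum_zd^{-\alpha(z)-\alpha'(z)}\le\tfrac12\sum_z\big(d^{-2\alpha(z)}+d^{-2\alpha'(z)}\big)\le4.$$
This proves (3.3).

Insert (3.3) into (3.2), and apply Lemma 3 to each of the $2l+1$ values of $j-i$. We obtain the bound
$$CW(y)\sum_{l\ge0}(l+1)^3\sum_{k\ge0}\ \sup_{t\in[T+k,T+k+1]}q_l(t).$$
We have $p_{t+r}(o,z)\ge\exp(-r)\,p_t(o,z)$, and $p_t$ increases with $\lambda$. We may therefore take
$$\chi(T)=C\sum_{l\ge0}(l+1)^3\int_T^\infty p_t^{\lambda_2}(o,x_l)\,dt.$$
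It tends to 0 by dominated convergence, since $G_l(\lambda_2)\le Cd^{-l/2}$. ∎

### 3.3 The weight of a pivotal point

**Proposition 4.** *For all $y$,*
$$cW(y)\le\Pi(y)\le CW(y).\tag{3.4}$$
*Moreover, there is a function $\kappa:I\to[c,C]$, left-continuous at $\lambda_2$, such that $\Pi(y)/W(y)\to\kappa(\lambda)$ as the distance from $y$ to $[o,x]$ tends to infinity, uniformly in $n$ and $\lambda$.*

*Proof.* The upper bound follows from $\Pi(y)\le G(o,y)G(y,x)$.

For the lower bound, take $D=T$ in Lemma 4, so that every bypass has duration at least $T$. Let $\mathcal A=\{(o,-s)\to(x,T+t)\}$. Let $\mathcal E$ be the event that $\gamma_1$ and $\gamma_2$ exist and $\mathcal A$ fails. For a fixed large $T$,
$$\mathbf M(\mathcal E)\ge G(o,y)G(y,x)-\chi(T)W(y)\ge cW(y).$$

On $\mathcal E$, erasing the marks on $\{y\}\times[0,T]$ makes $\mathcal A$ occur. Let $\mathbf P^{(\nu)}$ be the law under which these marks have rate $\nu\in[0,1]$. Its density with respect to $\mathbf P$ is at most $\exp(T)$. For fixed $s,t$, Russo's formula gives
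$$\mathbf P(\mathcal E)\le\mathbf P^{(0)}(\mathcal A)-\mathbf P^{(1)}(\mathcal A)\le\exp(T)\int_0^T\mathbf P\big((y,r)\text{ is pivotal for }\mathcal A\big)\,dr.$$
Integrating over $s,t$ gives $\mathbf M(\mathcal E)\le T\exp(T)\,\Pi(y)$. This proves (3.4).

For the convergence, we approximate $\Pi(y)$ by the local quantity
$$\Pi_R(y)=(\Gamma_o\otimes\Gamma_x)\big(A\cap B\cap B_R(y)=\{y\}\big).$$
Realise $A$ and $B$ under $\mathbf M$ with $D=0$. If they contribute to $\Pi_R(y)-\Pi(y)$, there is a path $\gamma_3$ through a point $(z,0)$ with $z\notin B_R(y)$. Either the bypass has duration at least $T$, or $\gamma_3$ leaves $\gamma_1$ at an arrow in the time interval $(-T,0)$.

Lemma 4 covers the first case. In the second, use the BK inequality and $G(o,v)\le C\beta^{|y|-|v-y|}$. We get
$$0\le\frac{\Pi_R(y)-\Pi(y)}{W(y)}\le\chi(T)+C\sum_{v\sim v'}\ \sum_{z\notin B_R(y)}\underline\beta^{-|v-y|}\int_0^Tp_r^{\lambda_2}(v,y)\,p_r^{\lambda_2}(v',z)\,dr.$$
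The last term does not depend on $y$. By (2.1), it is the tail of a convergent series. Letting $R\to\infty$ and then $T\to\infty$ shows that $\Pi_R/W\to\Pi/W$ uniformly in $y$, $n$ and $\lambda$.

Now let $y$ be at distance $k\ge R$ from $[o,x]$. The geodesics from $y$ to $o$ and to $x$ coincide inside $B_R(y)$, and both have length at least $k$. Identify $B_R(y)$ with $B_R(o)$ so that their common part becomes $x_0,x_{-1},\dots,x_{-R}$. By Theorem 1(ii) and invariance under automorphisms, as $k\to\infty$,
$$\frac{\Pi_R(y)}{W(y)}\longrightarrow\kappa_R(\lambda):=\sum_{\substack{F,F'\subset B_R(o)\\F\cap F'=\{o\}}}g_{R,F}(\lambda)\,g_{R,F'}(\lambda),$$
uniformly in $n$ and $\lambda$.

Since $\Pi_R/W\to\Pi/W$ uniformly, the sequence $(\kappa_R)$ is uniformly Cauchy on $I$, and its limit $\kappa$ is the required limit of $\Pi/W$. It inherits left-continuity from the $\kappa_R$, and its bounds from (3.4). ∎

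### 3.4 Conclusion of the proof of Theorem 2

Set $\Delta(\lambda)=1-d\beta(\lambda)^2$. By the appendix and left-continuity, $\Delta(\lambda)\to0$ as $\lambda\uparrow\lambda_2$.

For $k\ge1$, exactly $((n+1)(d-1)+2)\,d^{k-1}$ vertices lie at distance $k$ from $[o,x_n]$. Each has $W(y)=\beta^{n+2k}$. If $\Delta$ vanished at some $\lambda<\lambda_2$, it would vanish on $[\lambda,\lambda_2]$. Then (3.1) and (3.4) would give $G_0(\lambda_2)=\infty$, contradicting Proposition 3. So $\Delta>0$ below $\lambda_2$, as proved in [11].

Summing Proposition 4 over $k$ gives, as $\lambda\uparrow\lambda_2$ and uniformly in $n\ge0$,
$$\frac{d}{d\lambda}(\lambda G_n)=\frac{(n+1)(d-1)+2}{d}\,\beta^n\,\frac{\kappa(\lambda_2)+o(1)}{\Delta(\lambda)}.\tag{3.5}$$
Derivatives are understood almost everywhere, for locally absolutely continuous functions. Define
$$\Theta=\frac{(d-1)\,\kappa(\lambda_2)}{d\,\lambda_2\,g(\lambda_2)}\in(0,\infty).$$

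Fix $\varepsilon>0$. By (3.5) and Theorem 1, there is a left neighbourhood of $\lambda_2$ on which, for all large $n$,
$$\frac{\Theta-\varepsilon}{\Delta}\le\frac1n\,\frac{d}{d\lambda}\log(\lambda G_n)\le\frac{\Theta+\varepsilon}{\Delta}.$$
Integrate over a compact subinterval not containing $\lambda_2$, and let $n\to\infty$. It follows that $\log\beta$ is locally Lipschitz there, and that $(\log\beta)'=(\Theta+o(1))/\Delta$. Consequently,
$$(\Delta^2)'=-4\Delta(1-\Delta)(\log\beta)'=-4\Theta+o(1).$$
Integrating up to $\lambda_2$, we obtain
$$\Delta(\lambda)\sim2\sqrt{\Theta(\lambda_2-\lambda)}.\tag{3.6}$$

Since $d^{-1/2}-\beta\sim\Delta/(2\sqrt d)$, this proves (i), with $C_d=\sqrt{\Theta/d}$. Part (ii) follows from (1.3). For (iii), take $n=0$ in (3.5), substitute (3.6) and integrate. This gives
$$C_d'=\frac{(d+1)\,\kappa(\lambda_2)}{d\,\lambda_2\sqrt\Theta}.$$
The finiteness of $G_0(\lambda_2)$ is part of Proposition 3. ∎

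## 4 An application of Theorem 2 to the last infection of the root

For the branching random walk at its second critical value, the mean number of particles at the root decays like $t^{-3/2}$. We prove the integrated form of this law for the contact process. We do not prove a pointwise estimate.

**Theorem 3.** *Let $\lambda=\lambda_2$. For all $T\ge1$,*
$$cT^{-1/2}\le\mathbf P(o\in\xi_t\text{ for some }t\ge T)\le\int_T^\infty p_t(o,o)\,dt\le CT^{-1/2}.$$

*Proof.* It suffices to consider large $T$. For small $s>0$, add marks at rate $s$. The resulting process has parameter $\lambda_s=\lambda_2/(1+s)$, with time sped up by the factor $1+s$. A given path of duration $t$ avoids the new marks with probability $\exp(-st)$. Hence
$$\int_0^\infty\exp(-st)\,p_t(x,y)\,dt\le\frac{G^{\lambda_s}(x,y)}{1+s}.\tag{4.1}$$

We also have $t\,p_t(o,z)\le\int_0^t\sum_yp_r(o,y)\,p_{t-r}(y,z)\,dr$. By (4.1), Proposition 3 and (3.6),
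$$\int_0^\infty t\exp(-st)\,p_t(o,z)\,dt\le\sum_yG^{\lambda_s}(o,y)\,G^{\lambda_s}(y,z)\le C(|z|+1)\,d^{-|z|/2}s^{-1/2}.\tag{4.2}$$
Apply this on the intervals $[2^jT,2^{j+1}T]$, with $s=1/(2^jT)$, and sum over $j\ge0$. We obtain
$$\Psi_z(T):=\int_T^\infty p_t(o,z)\,dt\le C(|z|+1)\,d^{-|z|/2}\,T^{-1/2}.\tag{4.3}$$
This proves the last inequality of the theorem. The middle one holds because an infected vertex stays infected for a further time of mean 1.

For the first inequality, (4.1) and Theorem 2(iii) give
$$c\sqrt s\le\int_0^\infty(1-\exp(-st))\,p_t(o,o)\,dt\le s\int_0^Tt\,p_t(o,o)\,dt+\Psi_o(T).$$
By (4.2), the first term on the right is at most $Cs\sqrt T$. Taking $s=\varepsilon/T$ with a small fixed $\varepsilon$ yields $\Psi_o(T)\ge cT^{-1/2}$.

Let $X$ be the occupation time of $o$ after $T$, so that $\mathbf E[X]=\Psi_o(T)$. Estimate $\mathbf E[XL_o]$ as in (2.5). One of the two portions of the path leading to the point counted by $X$ must last at least $T/2$. Using (4.3) for that portion gives
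$$\mathbf E[X^2]\le\mathbf E[XL_o]\le CT^{-1/2}\sum_v(|v|+1)\,d^{-3|v|/2}\le CT^{-1/2}.$$
Therefore $\mathbf P(X>0)\ge\mathbf E[X]^2/\mathbf E[X^2]\ge cT^{-1/2}$. ∎

## A Appendix

The following identity is not claimed as new; see [12]. We derive it from Proposition 3, using Liggett's weight function [16].

**Proposition 5.** $\beta(\lambda_2)=d^{-1/2}$.

*Proof.* Give each vertex a level $l(y)\in\mathbb Z$, with $l(o)=0$, so that every vertex has one neighbour one level below it and $d$ neighbours one level above it. Splitting according to the number of downward steps from $o$ gives
$$\sum_{|y|=n}d^{-l(y)/2}\le(n+1)\,d^{n/2}.$$
The function $\Phi(t)=\sum_yp_t(o,y)\,d^{-l(y)/2}$ is submultiplicative, by the union bound and homogeneity. By (2.1), it is locally bounded in $t$ and, for fixed $t$, continuous in $\lambda$.

Suppose that $\beta(\lambda_2)<d^{-1/2}$. Proposition 3 gives $\int_0^\infty\Phi(t)\,dt<\infty$ at $\lambda_2$, so $\Phi(t_0)<1$ for some $t_0$. This remains true for some $\lambda>\lambda_2$. At that rate $\Phi$ decays exponentially, so $G_0<\infty$. The root then almost surely has a last infection time, contradicting the definition of $\lambda_2$. Together with (1.2), this proves the claim. ∎
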